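\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill$\Box$\par\bigskip}

\begin{document}

\title{Runge approximation for the $p$-Laplace equation and reconstruction of an unknown inclusion inside a power-law conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Conductors in which the current is a power of the electric field are described by the weighted $p$-Laplace equation. In this paper, we study the identification of their internal structure from measurements on an arbitrarily small part of the boundary, for every exponent $1<p<\infty$, $p\neq2$, and every dimension $n\geq2$. We first prove Runge's theorem for this nonlinear equation: a function which is $p$-harmonic near a compact set with connected complement is a $C^1$ limit, on that set, of entire $p$-harmonic functions. No unique continuation principle for the $p$-Laplacian is needed. We then justify a sampling method which recovers an inclusion itself, whereas the earlier methods recover its convex hull. We also show that a piecewise constant conductivity is uniquely determined when its Lipschitz partition is unknown. Finally, inside a Lipschitz inclusion, the indicator function is shown to be comparable to the $n$-th power of the distance to the interface.
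\end{abstract}

\section{Introduction}

Many conducting materials violate Ohm's law. In varistor ceramics and superconductors, for instance, the current is commonly modeled by a power of the electric field. To inspect such a body without damaging it, one applies voltages on an accessible part of its surface and records the dissipated power. A defect changes this power, and one would like to compute its location and shape from the change.

The mathematical model is the following. Let $\Omega\subset\R^n$ $(n\geq2)$ be a bounded Lipschitz domain and $\Gamma$ a nonempty relatively open subset of $\partial\Omega$. Let $1<p<\infty$, and let the conductivity $\sigma$ be measurable and bounded between positive constants. A voltage $f$ which vanishes outside $\Gamma$ produces the potential $u$ satisfying
\begin{equation}\label{eq:mp}
\left\{\begin{array}{ll}
\dv(\sigma|\nabla u|^{p-2}\nabla u)=0&\textrm{ in }\Omega,\\
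u=f&\textrm{ on }\partial\Omega.
\end{array}\right.
\end{equation}
The measured data are the powers $E_\sigma(f)=\int_\Omega\sigma|\nabla u|^p\,dx$. They equal $\langle\Lambda_\sigma f,f\rangle$, where $\Lambda_\sigma$ is the nonlinear Dirichlet-to-Neumann map. The inverse problem is to find from $E_\sigma$ the set where $\sigma$ differs from a constant background or, more generally, a piecewise constant $\sigma$.

For $p=2$ this is well understood. Uniqueness theorems go back to Kohn and Vogelius \cite{KV} and Isakov \cite{Is}. Inclusions can be reconstructed by the probe method \cite{Ik}, by sampling and factorization methods \cite{CK,KG}, and by the monotonicity method \cite{HU,GJZ}. Behind these results lies the Runge approximation theorem of Lax and Malgrange \cite{Lax,Mal}, or a variant of it such as the localized potentials of \cite{Ge}. Nonlinear inclusions in a linear background are treated in \cite{Mo}.

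For $p\neq2$ the problem was introduced by Salo and Zhong \cite{SZ}, who determined $\sigma$ on the boundary. Brander \cite{Br} determined its gradient there. Brander, Kar and Salo \cite{BKS} recovered the convex hull of an inclusion from data on the whole boundary, and the regularity and jump assumptions were removed in \cite{BHKS}. These methods test with solutions concentrating in half-spaces, which is why they stop at the convex hull. Guo, Kar and Salo \cite{GKS} proved uniqueness for ordered pairs of sufficiently regular conductivities in the plane, and in higher dimensions near a constant. C\^arstea and Feizmohammadi \cite{CF} proved uniqueness for smooth conductivities in the plane and for a class of real-analytic ones when $n\geq3$, by linearizing at solutions without critical points. Linearization leads to the anisotropic Calder\'on problem, whose smooth case has recently been announced in \cite{OAI}; that result does not cover discontinuous coefficients. To our knowledge, the reconstruction of a general nonconvex inclusion, the uniqueness for piecewise constant conductivities, and Runge's theorem itself have remained open for $p\neq2$.

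In this paper, we settle these three questions. The plan is taken from the work of Nakamura and Wang \cite{NW} on a Robin cavity in a heat conductor, which develops the linear sampling method of Colton and Kirsch \cite{CK}. They show that the fields generated from the outer boundary are dense on the boundary of the cavity, use them to approximate a singular solution, and read off the distance to the cavity from the size of an indicator function. Their denseness proof uses a transposed operator and unique continuation. Equation \eqref{eq:mp} has no transpose, and no unique continuation principle is available for it when $n\geq3$. Our main task is therefore to prove denseness in another way.

The proof has two new ingredients. First, we construct axially symmetric solutions whose gradient is very large inside the wall of a pipe and very small on its surface. Here the equation is two-dimensional, and the linear Runge theorem can be combined with a fixed point argument. Second, we use these solutions to change the medium seen by an additional field of moderate size. The wall acts on such a field as a perfect conductor if $p>2$ and as a perfect insulator if $p<2$. A bundle of pipes thus carries prescribed voltages, or prescribed currents, from the boundary to the interior. This leads to:

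(i) Runge's theorem for the $p$-Laplace equation (Theorems \ref{th:dense} and \ref{th:runge});

(ii) a pointwise reconstruction of an inclusion of arbitrary shape with connected complement, with an estimate of the distance to its boundary (Theorems \ref{th:sampling} and \ref{th:distance});

(iii) uniqueness for piecewise constant conductivities with unknown interfaces (Theorem \ref{th:unique}).

Some of the tools are borrowed. The reduction of the planar $p$-Laplace equation to a Beltrami equation is due to Bojarski and Iwaniec \cite{BI}; see \cite{AS,GKS} for weighted versions. Freezing the coefficients and applying a fixed point theorem is a familiar device in approximate controllability \cite{FPZ}. Limits in which a nonlinear material becomes a perfect conductor or insulator were studied in \cite{Co} for composites of materials with different growth exponents. The transmission of boundary values along highly conducting fibers is known in homogenization \cite{BB}. In our argument the fibers are not present in the material, but are created by the boundary data.

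Section \ref{FP} collects the facts we need on the forward problem. Section \ref{RA} proves the approximation theorems, and Section \ref{IP} applies them to the inverse problem. The indicator function is estimated near the interface in Section \ref{asy}. Section \ref{con} closes with some remarks.

\section{The variational method for the forward problem}\label{FP}

Throughout the paper, $n\geq2$, $1<p<\infty$, $p\neq2$ and $p'=p/(p-1)$. Conductivities are defined on all of $\R^n$, although only their values in $\Omega$ affect the data. Elements of $W^{1,p}_0(O)$ are extended by zero. For $\xi,\zeta\in\R^n$ put
\[
A(\xi):=|\xi|^{p-2}\xi,\qquad R(\xi,\zeta):=\tfrac1p|\xi+\zeta|^p-\tfrac1p|\xi|^p-A(\xi)\cdot\zeta .
\]
Homogeneity, strict convexity and Taylor's formula give the standard bounds
\begin{equation}\label{eq:R}
c\,(|\xi|+|\zeta|)^{p-2}|\zeta|^2\leq R(\xi,\zeta)\leq C\,(|\xi|+|\zeta|)^{p-2}|\zeta|^2 .
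\end{equation}

Let $O$ be a bounded open set. We call $u\in W^{1,p}(\R^n)$ a \emph{solution in $O$} if $\int\sigma A(\nabla u)\cdot\nabla w\,dx=0$ for all $w\in W^{1,p}_0(O)$. For each $f\in W^{1,p}(\R^n)$ there is exactly one solution in $f+W^{1,p}_0(O)$, and it minimizes $\int_O\sigma|\nabla u|^p\,dx$ in this class.

Local solutions for $\sigma=1$ are called $p$-harmonic. They satisfy the strong maximum principle \cite{Li}. By \cite{DiB,Le}, there is $\alpha>0$ such that a $p$-harmonic function in $B(y,\rho)$ satisfies
\begin{equation}\label{eq:reg}
\sup_{B(y,\rho/2)}|\nabla u|+\rho^\alpha[\nabla u]_{C^\alpha(B(y,\rho/2))}\leq C\Big(\rho^{-n}\int_{B(y,\rho)}|\nabla u|^p\,dx\Big)^{1/p}.
\end{equation}
In particular, if gradients of $p$-harmonic functions converge in $L^p$, they converge locally uniformly.

The following monotonicity inequality is from \cite{BKS}. We include its short proof.

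\begin{lemma}\label{lem:mono}
Let $u_1$ solve \eqref{eq:mp} with conductivity $\sigma_1$, and let $\sigma_2$ be another conductivity. Then
\[
(p-1)\int_\Omega\sigma_1\Big(1-\big(\sigma_1/\sigma_2\big)^{\frac1{p-1}}\Big)|\nabla u_1|^p\,dx\leq E_{\sigma_2}(f)-E_{\sigma_1}(f)\leq\int_\Omega(\sigma_2-\sigma_1)|\nabla u_1|^p\,dx .
\]
\end{lemma}
\begin{pf}
The upper bound holds because $u_1$ competes in the minimization for $\sigma_2$. Let $u_2$ be the solution for $\sigma_2$ and $J=\sigma_1A(\nabla u_1)$. Young's inequality gives
\[
\sigma_2|\nabla u_2|^p\geq pJ\cdot\nabla u_2-(p-1)\sigma_2^{-1/(p-1)}|J|^{p'}.
\]
Integrating and using $\int_\Omega J\cdot\nabla u_2\,dx=E_{\sigma_1}(f)$, we get the lower bound.
\end{pf}

Let $\mathcal F_\Gamma$ be the space of $f\in W^{1,p}(\R^n)$ whose trace vanishes on $\partial\Omega\setminus\Gamma$.

\medskip
{\bf Inverse Problem:} From $E_\sigma(f)$, $f\in\mathcal F_\Gamma$, find the inclusion or the piecewise constant conductivity.

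\section{The Runge approximation for the $p$-Laplace equation}\label{RA}

In this section, we prove that solutions generated from the boundary are dense among local solutions. We prepare four lemmas. The first concerns axially symmetric $p$-harmonic functions, written in the meridian variables $(r,t)$.

\begin{lemma}\label{lem:plane}
Let $Q=(r_1,r_2)\times(t_1,t_2)$ with $r_1>0$. Let $K_0,K_1\subset\overline Q$ be disjoint compact sets such that $\R^2\setminus(K_0\cup K_1)$ is connected. For every $\varepsilon>0$ there is a weak solution $U\in C^1(\overline Q)$ of
\begin{equation}\label{eq:axi}
\dv\big(r^{n-2}|\nabla U|^{p-2}\nabla U\big)=0\quad\textrm{ in }Q
\end{equation}
with $|\nabla U|\leq\varepsilon$ on $K_0$ and $|\nabla U|\geq1/\varepsilon$ on $K_1$.
\end{lemma}
\begin{pf}
We seek $\nabla U=e^\rho\tau$ with $\tau=(\cos\theta,\sin\theta)$ and $\rho,\theta\in W^{1,q}(Q)$ for some $q>2$. Put $\tau^\perp=(-\sin\theta,\cos\theta)$. The field $e^\rho\tau$ is curl free, and its potential solves \eqref{eq:axi}, exactly when
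\begin{equation}\label{eq:sys}
\partial_{\tau^\perp}\rho-\partial_\tau\theta=0,\qquad (p-1)\partial_\tau\rho+\partial_{\tau^\perp}\theta=-\frac{n-2}{r}\cos\theta .
\end{equation}
Let $z=r+it$, $\kappa=\sqrt{p-1}$ and $F=\kappa\rho-i\theta$. Then \eqref{eq:sys} says that $\kappa\partial_\tau F+i\partial_{\tau^\perp}F=-(n-2)r^{-1}\cos\theta$. Since $\partial_\tau=e^{i\theta}\partial+e^{-i\theta}\bar\partial$ and $i\partial_{\tau^\perp}=-e^{i\theta}\partial+e^{-i\theta}\bar\partial$, this is the Beltrami equation
\begin{equation}\label{eq:bel}
\bar\partial F=\mu_F\,\partial F+g_F\quad\textrm{ in }Q,\qquad
\mu_F:=\frac{1-\kappa}{1+\kappa}e^{2i\theta},\quad g_F:=-\frac{(n-2)e^{i\theta}\cos\theta}{(1+\kappa)r},
\end{equation}
where $\theta=-\operatorname{Im}F$. We define $\mu_F$ and $g_F$ by these formulas for every $F\in C(\overline Q;\C)$ and extend them by zero. They depend continuously on $F$ in $L^\infty$. Moreover, $|\mu_F|\leq\mu_0:=|1-\kappa|/(1+\kappa)<1$, and $g_F$ is bounded independently of $F$.

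We recall some facts from \cite[Chapters 3--5]{AIM}. Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms, so that $\bar\partial\mathcal C=I$ and $\partial\mathcal C=\mathcal S$. There is $q>2$ with $\mu_0\|\mathcal S\|_{L^q\to L^q}<1$. The operator $\mathcal C$ maps $L^q(Q)$ boundedly into $W^{1,q}(\C)$ and compactly into the continuous functions on $\C$ vanishing at infinity. The functions
\[
\chi_F:=z+\mathcal C(I-\mu_F\mathcal S)^{-1}\mu_F,\qquad s_F:=\mathcal C(I-\mu_F\mathcal S)^{-1}g_F
\]
satisfy $\bar\partial\chi_F=\mu_F\partial\chi_F$ and $\bar\partial s_F=\mu_F\partial s_F+g_F$, and $\chi_F$ is a quasiconformal homeomorphism of $\C$. Finally, a nonconstant uniform limit of quasiconformal homeomorphisms of $\C$ with uniformly bounded distortion is a homeomorphism of $\C$.

It follows that $\chi_F$ and $s_F$ depend continuously on $F$, and range over relatively compact sets, for the uniform distance. In particular $|s_F|\leq C_0$. The closure $\mathcal X$ of the family $\{\chi_F\}$ is a compact set of homeomorphisms of $\C$.

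Fix $N>0$. For $\chi\in\mathcal X$, the set $\chi(K_0)\cup\chi(K_1)$ has connected complement. The classical Runge theorem therefore gives a polynomial $h$ with
\begin{equation}\label{eq:h}
\operatorname{Re}h\circ\chi<-N\ \textrm{ on }K_0,\qquad \operatorname{Re}h\circ\chi>N\ \textrm{ on }K_1 .
\end{equation}
This condition is open in $\chi$. Hence there are polynomials $h_1,\dots,h_m$ and a continuous partition of unity $\lambda_1,\dots,\lambda_m$ on $\mathcal X$ such that $(h_j,\chi)$ satisfies \eqref{eq:h} whenever $\lambda_j(\chi)>0$. The map
\[
F\mapsto\sum_{j=1}^m\lambda_j(\chi_F)\,h_j\circ\chi_F+s_F
\]
is continuous from $C(\overline Q;\C)$ into a compact subset of this space. By Schauder's theorem it has a fixed point $F$. The $\lambda_j(\chi_F)$ are numbers, so $F$ belongs to $W^{1,q}(Q)$ and solves \eqref{eq:bel}. Since \eqref{eq:h} is convex in $h$, we have $\kappa\rho<C_0-N$ on $K_0$ and $\kappa\rho>N-C_0$ on $K_1$. It remains to take $N$ large.
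\end{pf}

Write $x=(x',x_n)$. By a \emph{pipe} of height $H$ we mean a set
\[
P=\{x:\ r_1<|x'-a|<r_2,\ b<x_n<H\},\qquad 0<r_1<r_2,\quad a\in\R^{n-1},\quad b<H .
\]
Thus $P$ is only the wall, and its closure does not meet the axis. Its \emph{top} is $\overline P\cap\{x_n=H\}$.

\begin{lemma}\label{lem:pipe}
For every pipe $P$ and all large $k$ there are $Y_k\in C^1(\overline P)$ and $J_k\in C(\overline P;\R^n)$, vanishing near the lateral and bottom faces of $P$, with the following properties.
\begin{itemize}
\item[(a)] The extension of $J_k$ by zero is divergence free outside the top of $P$.
\item[(b)] At each point of $P$, either $J_k=A(\nabla Y_k)$, or else $|\nabla Y_k|\leq1$ and $|J_k-A(\nabla Y_k)|\leq1/k$.
\item[(c)] $|\nabla Y_k|\to\infty$ locally uniformly in $P$.
\end{itemize}
\end{lemma}
\begin{pf}
Put $r=|x'-a|$, $t=x_n$ and $Q=(r_1,r_2)\times(b,H)$. Let $\delta$ denote the distance to the union of the bottom and the two vertical sides of $Q$. The set $K_0=\overline Q\cap\{\delta\leq2/k\}$ is U-shaped, and $K_1=\overline Q\cap\{\delta\geq3/k\}$ is a rectangle. The gap between them is open at the top, so Lemma \ref{lem:plane} applies. Let $U$ be the resulting solution, with $\varepsilon<1/k$ to be chosen.

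By \eqref{eq:axi} there is $Z\in C^1(\overline Q)$ with $(-\partial_tZ,\partial_rZ)=r^{n-2}|\nabla U|^{p-2}\nabla U$. Normalize $U$ and $Z$ to vanish at $(r_1,b)$. Integration along paths in $K_0$ gives $|U|\leq C\varepsilon$ and $|Z|\leq C\varepsilon^{p-1}$ on $K_0$. Take a smooth function $\eta$, independent of $\varepsilon$, which is zero where $\delta\leq1/k$ and one on $\overline Q\setminus K_0$. Define
\[
Y_k:=\eta U,\qquad J_k:=r^{2-n}\Big(-\partial_t(\eta Z)\frac{x'-a}{r},\ \partial_r(\eta Z)\Big).
\]
Property (a) follows from the formula for the divergence in cylindrical coordinates, after approximating $Z$ in $C^1$ by smooth functions. Outside $K_0$ we have $Y_k=U$ and $J_k=A(\nabla Y_k)$. On $K_0$ both $\nabla Y_k$ and $J_k$ tend to zero uniformly as $\varepsilon\to0$. This gives (b) for small $\varepsilon$, and (c) holds because $|\nabla Y_k|\geq k$ on $K_1$.
\end{pf}

By a \emph{dent} we mean a set which, in some Cartesian coordinates, has the form
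\[
V=\{x:\ x'\in\omega,\ \gamma(x')<x_n<H\}.
\]
Here $\omega\subset\R^{n-1}$ is an open ball, and $\gamma$ is Lipschitz on $\overline\omega$ with $\gamma<H$ in $\omega$ and $\gamma=H$ on $\partial\omega$. The \emph{lid} of $V$ is $\overline\omega\times\{H\}$. A right circular cone is a dent whose lid is its base. In the next two lemmas we assume that
\begin{equation}\label{eq:hyp}
O\textrm{ is bounded and open},\qquad \overline O\textrm{ does not meet the lid of }V,\qquad \sigma\textrm{ is constant a.e.\ in }O\cap V .
\end{equation}
Dividing $\sigma$ by that constant, we take it to be one. A Lipschitz function on $\overline V$ which vanishes on the graph of $\gamma$ will be regarded as a Lipschitz function on $\R^n$ supported in $\overline V$. For this purpose it is tacitly multiplied by a cut-off in $x_n$ which is zero near $H$ and one on $\overline O\cap\overline V$. This changes nothing in $O$.

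We next show that pipes can be turned into insulators or conductors.

\begin{lemma}\label{lem:stiff}
Assume \eqref{eq:hyp}. Let $P\subset V$ be a finite union of disjoint pipes of height $H$, and let $\phi\in W^{1,p}(\R^n)$. If $p>2$, assume that $\nabla\phi=0$ a.e.\ in $O\cap P$. Then there are solutions $u_k=\phi+Y_k+w_k$ in $O$, where $Y_k$ is Lipschitz and vanishes outside $P$ and $w_k\in W^{1,p}_0(O)$, such that
\begin{equation}\label{eq:energy}
\limsup_{k\to\infty}\int_{O\setminus P}\sigma|\nabla\phi+\nabla w_k|^p\,dx\leq\int_{O\setminus P}\sigma|\nabla\phi|^p\,dx .
\end{equation}
If $p>2$, then also, with $C$ depending only on $n$, $p$ and the bounds of $\sigma$,
\begin{equation}\label{eq:wire}
\limsup_{k\to\infty}\|\nabla w_k\|_{L^p(O)}\leq C\|\nabla\phi\|_{L^p(O)},\qquad \lim_{k\to\infty}\|\nabla w_k\|_{L^1(P)}=0 .
\end{equation}
\end{lemma}
\begin{pf}
Let $Y_k$ and $J_k$ be the sums, over the pipes, of the objects in Lemma \ref{lem:pipe}. The tops lie in the lid, so $\dv J_k=0$ in $O$. Let $u_k=\phi+Y_k+w_k$ be the solution in $\phi+Y_k+W^{1,p}_0(O)$, and set
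\[
a_k:=\int_O\sigma R(\nabla Y_k,\nabla\phi+\nabla w_k)\,dx,\qquad b_k:=\int_O\sigma R(\nabla Y_k,\nabla\phi)\,dx .
\]
The energy of $u_k$ is at most that of $\phi+Y_k$. As $\sigma=1$ in $O\cap P$, this means that
\[
a_k\leq b_k-\int_OA(\nabla Y_k)\cdot\nabla w_k\,dx=b_k+\int_O\big(J_k-A(\nabla Y_k)\big)\cdot\nabla w_k\,dx .
\]
The last integrand vanishes unless $|\nabla Y_k|\leq1$. For $|\xi|\leq1$, \eqref{eq:R} gives $|\zeta|\leq C(1+R(\xi,\zeta))$. Hence, by (b),
\[
a_k\leq b_k+C'k^{-1}(1+a_k)
\]
with $C'$ independent of $k$.

The part of $b_k$ over $P$ is zero if $p>2$. If $p<2$, it tends to zero by (c) and dominated convergence, because then $R(\xi,\zeta)\leq C\min(|\zeta|^p,|\xi|^{p-2}|\zeta|^2)$. Therefore
\[
\limsup_{k\to\infty}a_k\leq\frac1p\int_{O\setminus P}\sigma|\nabla\phi|^p\,dx .
\]
Dropping the nonnegative part of $a_k$ over $P$ gives \eqref{eq:energy}.

Let $p>2$. The bound $R(\xi,\zeta)\geq c|\zeta|^p$ gives the first assertion of \eqref{eq:wire}. The bound $R(\xi,\zeta)\geq c|\xi|^{p-2}|\zeta|^2$ and (c) show that $\nabla w_k\to0$ in $L^2_{\rm loc}(P)$. Together with the $L^p$ bound, this gives the second assertion.
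\end{pf}

The central step is to fill in one dent.

\begin{lemma}\label{lem:dent}
Assume \eqref{eq:hyp}, and let $G$ be an open set containing $\overline V$. If $v$ is a solution in $O\setminus\overline V$, then there are solutions $u$ in $O$ with $u-v\in W^{1,p}_0(O)+W^{1,p}_0(G)$ for which $\|u-v\|_{W^{1,p}(\R^n\setminus\overline V)}$ is arbitrarily small.
\end{lemma}
\begin{pf}
For $w\in W^{1,p}_0(O)$ put $X(w):=\|\nabla w\|_{L^p(O\setminus V)}$ and $Tw(x'):=w(x',\gamma(x'))$. From every point outside $V$ there starts a vertical ray which misses $V$. Also, $w$ vanishes near the lid. Integration in $x_n$ thus gives
\begin{equation}\label{eq:trace}
\|w\|_{L^p(\R^n\setminus V)}+\|Tw\|_{L^p(\omega)}\leq CX(w),\qquad Tw(x')=-\int_{\gamma(x')}^H\partial_nw\,dx_n .
\end{equation}
Fix $\varepsilon\in(0,1)$.

\medskip
\emph{Step 1: regularization of the voltage and the current.} We claim that there are $\beta\in C_c^\infty(\omega)$ and $\psi\in v+W^{1,p}_0(G)$, smooth near $\overline V$, such that $\|\psi-v\|_{W^{1,p}(\R^n)}\leq\varepsilon$ and, with $j:=|\beta|^{p-2}\beta$,
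\begin{equation}\label{eq:flux}
\Big|\int_{O\setminus V}\sigma A(\nabla\psi)\cdot\nabla w\,dx-\int_\omega j\,Tw\,dx'\Big|\leq\varepsilon X(w)\quad\textrm{ for all }w\in W^{1,p}_0(O).
\end{equation}
It is enough to consider $w\in C_c^\infty(O)$. Let $S_\delta=\{x'\in\omega,\ \gamma(x')-\delta<x_n<\gamma(x')\}$. Define $\lambda=1$ on $\overline V$, $\lambda=1-(\gamma(x')-x_n)/\delta$ in $S_\delta$, and $\lambda=0$ elsewhere. The discontinuities of $\lambda$ lie within distance $\delta$ of the lid. So $(1-\lambda)w\in W^{1,p}_0(O\setminus\overline V)$ for small $\delta$. With $J=\sigma A(\nabla v)$, the equation for $v$ yields
\[
\int_{O\setminus V}J\cdot\nabla w\,dx=\int_{S_\delta}J\cdot\nabla(\lambda w)\,dx
=\int_\omega j_\delta\,Tw\,dx'+\int_{S_\delta}J\cdot\big(\lambda\nabla w+(w-Tw)\nabla\lambda\big)\,dx ,
\]
where $j_\delta=\int_{\gamma-\delta}^{\gamma}J\cdot\nabla\lambda\,dx_n\in L^{p'}(\omega)$. We have $|\nabla\lambda|\leq C/\delta$ in $S_\delta$ and $\|w-Tw\|_{L^p(S_\delta)}\leq\delta X(w)$. Hence the last integral is at most $C\|J\|_{L^{p'}(S_\delta)}X(w)$ in modulus, and this is at most $\varepsilon X(w)/2$ for small $\delta$. Now mollify $v$ near $\overline V$ to get $\psi$, and approximate $j_\delta$ in $L^{p'}(\omega)$ by $|\beta|^{p-2}\beta$. The claim follows from \eqref{eq:trace} and the continuity of $A:L^p\to L^{p'}$.

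\medskip
\emph{Step 2: reduction to one inequality.} We shall apply Lemma \ref{lem:stiff} to suitable $P$ and $\phi$, where $\phi-\psi$ is Lipschitz and supported in $\overline V$. Put
\[
L(w):=\int_{O\setminus P}\sigma A(\nabla\phi)\cdot\nabla w\,dx .
\]
Since $R\geq0$ and $\phi=\psi$ outside $V$, \eqref{eq:energy} implies
\begin{equation}\label{eq:RL}
\int_{O\setminus V}\sigma R(\nabla\psi,\nabla w_k)\,dx\leq|L(w_k)|+\varepsilon/2\quad\textrm{ for large }k .
\end{equation}
In Steps 3 and 4 we find $P$, $\phi$ and a function $w=w_k$ which satisfies \eqref{eq:RL} and
\begin{equation}\label{eq:goal}
|L(w)|\leq\varepsilon X(w)+\varepsilon/2 .
\end{equation}
This suffices. Indeed, \eqref{eq:R} gives $|\zeta|^p\leq s^p|\xi|^p+C_sR(\xi,\zeta)$ for every $s>0$. Thus
\[
X(w)^p\leq s^p\big(\|\nabla v\|_{L^p(\R^n)}+1\big)^p+C_s'\,\varepsilon\,(X(w)+1),
\]
with $C_s'$ independent of $\varepsilon$. Letting first $\varepsilon$ and then $s$ tend to zero shows that $X(w)\to0$ as $\varepsilon\to0$. The solution $u=u_k$ equals $\psi+w$ outside $\overline V$, and $u-v\in W^{1,p}_0(O)+W^{1,p}_0(G)$. The lemma then follows from \eqref{eq:trace}.

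\medskip
\emph{Step 3: the case $p<2$.} We feed in the current $j$ through insulated channels. Define $\phi_0=\psi$ outside $V$ and
\[
\phi_0(x):=\psi(x',\gamma(x'))+\beta(x')(x_n-\gamma(x'))\quad\textrm{ in }V .
\]
Then $\nabla\phi_0=(\nabla'\phi_0,\beta)$ is bounded in $V$. Given $\eta\in(0,1)$, take $\Theta\in C_c^\infty(V;\R^{n-1})$ with $\|\nabla'\phi_0-\Theta\|_{L^p(V)}\leq\eta/2$.

For small $h>0$, Vitali's covering theorem provides finitely many disjoint closed balls $\overline B_i\subset\omega$, with centers $a_i$ and radii less than $h$, which cover $\omega$ up to measure $h$. Choose smaller concentric balls $B_i'$ whose union $\omega'$ satisfies $|\omega\setminus\omega'|\leq2h$. Let $m:\R^{n-1}\to\R^{n-1}$ be a Lipschitz map with $|m|\leq h$, equal to $x'-a_i$ in $B_i'$ and to zero outside $\bigcup B_i$. Set
\[
P:=\bigcup_i\,(B_i\setminus\overline{B_i'})\times\big(\max_{\overline B_i}\gamma,\ H\big),\qquad \phi:=\phi_0-\Theta\cdot m .
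\]
In the channels $V\cap\{x'\in\omega'\}$ we have $\nabla\phi=(\nabla'\phi_0-\Theta,\beta)+O(h)$. The rest of $V\setminus P$ has measure $O(h)$. There $\nabla\phi=\nabla\phi_0$ a.e., because either $m=0$, or the point lies within $O(h)$ of the graph, where $\Theta=0$. For small $h$ we therefore obtain
\[
\|\nabla\phi-1_{\omega'}\beta e_n\|_{L^p(O\cap V\setminus P)}\leq\eta,\qquad \|j\|_{L^{p'}(\omega\setminus\omega')}\leq\eta .
\]
Since $p<2$, we have $|A(\xi)-A(\zeta)|\leq C|\xi-\zeta|^{p-1}$. With the identity in \eqref{eq:trace}, this gives
\[
\Big|\int_{O\cap V\setminus P}A(\nabla\phi)\cdot\nabla w\,dx+\int_{\omega'}j\,Tw\,dx'\Big|\leq C\eta^{p-1}\|\nabla w\|_{L^p(O\setminus P)} .
\]
Adding \eqref{eq:flux}, we find
\[
|L(w)|\leq\varepsilon X(w)+C(\eta+\eta^{p-1})\|\nabla w\|_{L^p(O\setminus P)}\quad\textrm{ for all }w\in W^{1,p}_0(O).
\]
The norm $\|\nabla\phi\|_{L^p(O\setminus P)}$ is bounded independently of $\eta$. By \eqref{eq:energy}, so is $\|\nabla w_k\|_{L^p(O\setminus P)}$ for large $k$. Taking $\eta$ small and then $k$ large proves \eqref{eq:goal}.

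\medskip
\emph{Step 4: the case $p>2$.} We impose the voltage $\psi$ through thin wires. Define $\phi_0=\psi$ outside $V$ and $\phi_0(x):=\psi(x',\gamma(x'))$ in $V$. Let $0<\vartheta<1/4$, $h>0$ and $r=\vartheta h$. We use those $a\in h\mathbb Z^{n-1}$ for which $\overline B(a,2r)\subset\omega$ and $b_a:=\max_{\overline B(a,2r)}\gamma<H-r$. Put
\[
P_a:=\{r/2<|x'-a|<r,\ b_a+r<x_n<H\},\qquad P:=\bigcup_aP_a .
\]
Let $0\leq\chi_a\leq1$ be a cut-off on $V$ which equals one on $P_a$, vanishes unless $|x'-a|<2r$ and $x_n>b_a$, and satisfies $|\nabla\chi_a|\leq C/r$. Set
\[
\phi:=\phi_0-\sum_a\chi_a\big(\phi_0-\psi(a,\gamma(a))\big).
\]
Then $\phi$ is constant on each $O\cap P_a$. As $\phi_0$ is a Lipschitz function of $x'$ alone in $V$, the gradient of $\phi$ is bounded in $O\cap V$ independently of $\vartheta$ and $h$. It differs from $\nabla\phi_0$ on a set of measure at most $C\vartheta^{n-1}$. By Lemma \ref{lem:stiff}, we can choose $w^h=w_k$ satisfying \eqref{eq:RL} and
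\[
\|\nabla w^h\|_{L^p(O)}\leq M,\qquad\|\nabla w^h\|_{L^1(P)}\leq h ,
\]
with $M$ independent of $\vartheta$ and $h$. Since $\nabla\phi=0$ in $O\cap P$, H\"older's inequality gives
\begin{equation}\label{eq:L0}
\Big|L(w^h)-\int_O\sigma A(\nabla\phi_0)\cdot\nabla w^h\,dx\Big|\leq CM\vartheta^{(n-1)/p'} .
\end{equation}
We fix $\vartheta$ so that the right-hand side is at most $\varepsilon/4$.

Along a sequence $h\to0$, the functions $w^h$ converge to some $w^0$, weakly in $W^{1,p}_0(O)$ and strongly in $L^p$. Integration down the pipes from the lid gives $\|w^h\|_{L^1(P)}\leq Ch$. By periodicity, $1_P$ converges weakly-$*$ in $L^\infty$ to a positive multiple of $1_V$. Hence $w^0=0$ a.e.\ in $V$, and $Tw^0=0$ by \eqref{eq:trace}. So the integral in \eqref{eq:L0} converges to $\int_{O\setminus V}\sigma A(\nabla\psi)\cdot\nabla w^0\,dx$. By \eqref{eq:flux}, the modulus of this limit is at most $\varepsilon X(w^0)\leq\varepsilon\liminf X(w^h)$. Thus \eqref{eq:goal} holds for $w=w^h$ with $h$ small.
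\end{pf}

We say that $\sigma$ is \emph{admissible} in an open set $G$ if the following holds at every point of $G$. In some Cartesian coordinates centered at that point, there are a cylinder $N=\{|x'|<a,\ |x_n|<b\}\subset G$ and a Lipschitz function $g$ with $g(0)=0$ and $|g|<b/2$, such that $\sigma$ is a.e.\ constant on each of the two sides
\[
N_\pm:=N\cap\{\pm(x_n-g(x'))>0\}.
\]
The two constants may coincide. Nothing is required of $\sigma$ outside $G$. The denseness theorem now follows by iterating Lemma \ref{lem:dent}.

\begin{theorem}\label{th:dense}
Let $\Omega$ be any bounded open set, and let $G\subset\R^n$ be an open set none of whose components is contained in $\overline\Omega$. Suppose that $\sigma$ is admissible in $G$. Then for every compact $K\subset G$ there is a compact $K'\subset G$ with the following property. If $v$ is a solution in $\Omega\setminus K$ and $\varepsilon>0$, there is a solution $u$ in $\Omega$ such that
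\[
u-v\in W^{1,p}_0(\Omega)+W^{1,p}_0(G),\qquad\|u-v\|_{W^{1,p}(\R^n\setminus K')}<\varepsilon .
\]
\end{theorem}
\begin{pf}
For dents $V_1,\dots,V_m$ with closures in $G$, put $\mathcal R_j=(\R^n\setminus\overline\Omega)\cup V_1\cup\dots\cup V_j$. We call the sequence a \emph{chain} if, for each $j$, the lid of $V_j$ lies in $\mathcal R_{j-1}$ and $\sigma$ is a.e.\ constant in $V_j\setminus\mathcal R_{j-1}$. The empty chain is allowed. Let $\mathcal R$ be the union of the open sets $G\cap\mathcal R_m$ over all chains. A concatenation of chains is a chain, so every compact subset of $\mathcal R$ lies in the set $\mathcal R_m$ of a single chain. We show that $\mathcal R=G$.

Let $B\subset G$ be a ball which meets $\mathcal R$ and on which $\sigma$ is constant. Every point of $B$ lies in a thin cone whose closure is in $B$ and whose base is in $\mathcal R$. This cone can be appended to a chain covering its base, and so $B\subset\mathcal R$. Consequently, $\mathcal R$ contains every connected open subset of $G$ which meets $\mathcal R$ and on which $\sigma$ is constant.

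Now let $x\in G\cap\overline{\mathcal R}$, and let $N$ be its cylinder. The open set $\mathcal R$ meets one of the sides. After reversing the $x_n$-axis if necessary, we thus have $N_+\subset\mathcal R$. Take a cone $V=\{\gamma(x')<x_n<3b/4\}$ with $x\in V$ and $\overline V\subset N$. Its lid lies in $N_+$. The set $V\cap N_+$ is a dent with the same lid, defined by $\max(\gamma,g)$. To a chain covering this lid we can append first $V\cap N_+$ and then $V$. Hence $x\in\mathcal R$. So $\mathcal R$ is open and closed in $G$. It meets every component of $G$, and therefore $\mathcal R=G$.

Choose a chain with $K\subset\mathcal R_m$, and put $K'=\overline V_1\cup\dots\cup\overline V_m$ and $O_j=\Omega\setminus(\overline V_1\cup\dots\cup\overline V_j)$. Then $v$ is a solution in $O_m$. The set $\overline O_{j-1}$ is disjoint from the open set $\mathcal R_{j-1}$, so the pair $(O_{j-1},V_j)$ satisfies \eqref{eq:hyp}. We apply Lemma \ref{lem:dent} successively for $j=m,\dots,1$, each time with an error less than $\varepsilon/m$. This produces the required solution in $O_0=\Omega$.
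\end{pf}

For $\sigma=1$ we obtain Runge's theorem in its classical form.

\begin{theorem}\label{th:runge}
Let $\Omega\subset\R^n$ be any open set, and let $K\subset\Omega$ be a compact set such that no component of $\Omega\setminus K$ is relatively compact in $\Omega$. If $v$ is $p$-harmonic near $K$ and $\varepsilon>0$, then there is a $p$-harmonic function $u$ in $\Omega$ with
\[
\max_K\big(|u-v|+|\nabla u-\nabla v|\big)<\varepsilon .
\]
In particular, $u$ can be taken $p$-harmonic in $\R^n$ when $\R^n\setminus K$ is connected.
\end{theorem}
\begin{pf}
Let $\Omega'$ be open with $K\subset\Omega'\Subset\Omega$. After multiplication by a cut-off, $v$ belongs to $W^{1,p}(\R^n)$ and is $p$-harmonic in an open set $N$ with $K\subset N\subset\Omega'$. Apply Theorem \ref{th:dense} to $\Omega'$, to $G=\Omega\setminus K$ and to the compact set $\overline{\Omega'}\setminus N$. We get $p$-harmonic functions in $\Omega'$ which converge to $v$ in $W^{1,p}$ on a fixed neighborhood of $K$. By \eqref{eq:reg}, they converge uniformly on $K$ together with their gradients.

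The sets $\{x\in\Omega:|x|\leq l,\ \dist(x,\R^n\setminus\Omega)\geq1/l\}$ satisfy the hypothesis made on $K$. So there is an exhaustion $K=K_0\subset K_1\subset\cdots$ of $\Omega$ by such compact sets. Starting from $v_0=v$, choose $v_{j+1}$, $p$-harmonic near $K_{j+1}$, whose $C^1$ distance from $v_j$ on $K_j$ is less than $2^{-j-1}\varepsilon$. The sequence converges in $C^1_{\rm loc}(\Omega)$, and its limit is the desired function.
\end{pf}

\begin{remark}
The hypothesis on $K$ cannot be dropped. By the maximum principle, a nonconstant radial $p$-harmonic function on a closed spherical shell is not a uniform limit of entire ones.
\end{remark}

\section{The sampling method for the inverse problem}\label{IP}

We return to the bounded Lipschitz domain $\Omega$ and the measurement set $\Gamma$. A \emph{corridor} is a connected open set $G\not\subset\overline\Omega$ with $G\cap\partial\Omega\subset\Gamma$. For a corridor we have $W^{1,p}_0(\Omega)+W^{1,p}_0(G)\subset\mathcal F_\Gamma$. We begin with the nonlinear counterpart of the localized potentials of \cite{Ge}.

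\begin{lemma}\label{lem:loc}
Let $\sigma$ be admissible in a corridor $G$. Let $B$ be a ball with $\overline B\subset G\cap\Omega$ such that $\sigma$ is constant near $\overline B$. Then there are solutions $u_k\in\mathcal F_\Gamma$ in $\Omega$ with
\[
\nabla u_k\to e_1\ \textrm{ in }L^p(B),\qquad\nabla u_k\to0\ \textrm{ in }L^p(\Omega\setminus G).
\]
\end{lemma}
\begin{pf}
Take $v\in C_c^\infty(G\cap\Omega)$ equal to $x_1$ near $\overline B$. It is a solution outside a compact subset of $G\setminus\overline B$. Since $n\geq2$, the set $G\setminus\overline B$ is again a corridor. Apply Theorem \ref{th:dense} to it.
\end{pf}

Let $D\Subset\Omega$ be an open set such that $\Omega\setminus\overline D$ is connected. It may have several components, and no regularity of $\partial D$ is assumed. We suppose that, for some $c_0>0$,
\begin{equation}\label{eq:incl}
\sigma=1\ \textrm{ in }\Omega\setminus D,\qquad\textrm{and either }\ \sigma\geq1+c_0\ \textrm{ in }D\ \textrm{ or }\ \sigma\leq1-c_0\ \textrm{ in }D .
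\end{equation}
Let $u^f$ be the solution of \eqref{eq:mp} with conductivity one. Lemma \ref{lem:mono} gives
\begin{equation}\label{eq:gap}
c\int_D|\nabla u^f|^p\,dx\leq|E_\sigma(f)-E_1(f)|\leq C\int_D|\nabla u^f|^p\,dx .
\end{equation}
In analogy with the inf-criterion of the linear theory \cite{KG}, we define the indicator function at a sampling point $y\in\Omega$ by
\[
I(y):=\inf\big\{|E_\sigma(f)-E_1(f)|:\ f\in\mathcal F_\Gamma,\ |\nabla u^f(y)|=1\big\}.
\]
It involves only the measured data and the homogeneous conductor. Write $d(y):=\dist(y,\R^n\setminus D)$.

\begin{theorem}\label{th:sampling}
Assume \eqref{eq:incl}. Then $I(y)=0$ for $y\in\Omega\setminus\overline D$, and there is $c>0$ such that $I(y)\geq c\,d(y)^n$ for $y\in D$. In particular, $\overline D$ is the closure of $\{y\in\Omega:I(y)>0\}$.
\end{theorem}
\begin{pf}
For $y\in D$, combine \eqref{eq:gap} with \eqref{eq:reg} in the ball $B(y,d(y))$.

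Take a ball $B_0$ centered on $\Gamma$ with $B_0\cap\partial\Omega\subset\Gamma$ and $B_0\cap\overline D=\emptyset$. Then
\begin{equation}\label{eq:G}
G:=(\Omega\setminus\overline D)\cup B_0
\end{equation}
is a corridor. For $y\in\Omega\setminus\overline D$, apply Lemma \ref{lem:loc} with conductivity one and a small ball $B$ around $y$. We obtain $\int_D|\nabla u_k|^p\,dx\to0$ and, by \eqref{eq:reg}, $|\nabla u_k(y)|\to1$. The voltages $f_k=u_k/|\nabla u_k(y)|$ compete in the infimum, and \eqref{eq:gap} gives $I(y)=0$.
\end{pf}

Because corridors may cross interfaces, we can also identify inclusions inside inclusions, without any sign condition. We call $\sigma$ \emph{piecewise constant} if it is constant on each of finitely many disjoint Lipschitz subdomains of $\Omega$ whose closures cover $\overline\Omega$.

\begin{theorem}\label{th:unique}
Let $\sigma_1$ and $\sigma_2$ be piecewise constant, with possibly different partitions. If $E_{\sigma_1}(f)=E_{\sigma_2}(f)$ for all $f\in\mathcal F_\Gamma$, then $\sigma_1=\sigma_2$ a.e.\ in $\Omega$.
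\end{theorem}
\begin{pf}
We first prove the following assertion.

\smallskip
$(*)$ If $\sigma_1$ is admissible in a corridor $G$ and $\sigma_2-\sigma_1$ does not change sign in $G\cap\Omega$, then $\sigma_1=\sigma_2$ a.e.\ in $G\cap\Omega$.

\smallskip
Let $B$ and $u_k$ be as in Lemma \ref{lem:loc} for $\sigma_1$. If $\sigma_2\leq\sigma_1$ in $G\cap\Omega$, the upper bound in Lemma \ref{lem:mono} gives
\[
\int_B(\sigma_1-\sigma_2)|\nabla u_k|^p\,dx\leq C\int_{\Omega\setminus G}|\nabla u_k|^p\,dx .
\]
Letting $k\to\infty$, we get $\sigma_1=\sigma_2$ a.e.\ in $B$. If $\sigma_2\geq\sigma_1$, the lower bound gives the same conclusion. Such balls cover $G\cap\Omega$ up to a null set, which proves $(*)$.

Add $\R^n\setminus\overline\Omega$ to both partitions as a further cell. Let $Z$ be the closed set of points which lie in the closures of three cells of the same partition. A Lipschitz cell has density $1/2$ at $\mathcal H^{n-1}$-almost every point of its boundary, and three disjoint sets cannot all have density $1/2$ at one point. Hence $\mathcal H^{n-1}(Z)=0$.

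Choose a small ball $B_0$, centered on $\Gamma\setminus Z$ and disjoint from $Z$, such that $B_0\cap\partial\Omega\subset\Gamma$ and both conductivities are constant in $B_0\cap\Omega$. We define them in $B_0\setminus\Omega$ by these constants. Both are then admissible in $M:=(\Omega\cup B_0)\setminus Z$. This set is connected, because a closed $\mathcal H^{n-1}$-null set does not separate a domain. Every connected open set between $B_0$ and $M$ is a corridor.

By $(*)$, $\sigma_1=\sigma_2$ in $B_0$. Let $G_0$ be the largest connected open set with $B_0\subset G_0\subset M$ on which $\sigma_1=\sigma_2$ a.e. Suppose that $G_0\neq M$. It suffices to find a point $x\in M\cap\partial G_0$ and a ball $B\subset M$ around it in which $\sigma_2-\sigma_1$ does not change sign. Indeed, $(*)$ applied to $G_0\cup B$ then contradicts maximality.

Suppose first that one conductivity is constant near some $x\in M\cap\partial G_0$. The other takes at most two values near $x$. One of them is that constant, since $x\in\overline G_0$. So the difference does not change sign near $x$.

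Otherwise, take any $x\in M\cap\partial G_0$, and let $N^i$ be its cylinder for $\sigma_i$, $i=1,2$. As $\sigma_i$ is constant on the connected open sets $N^i_\pm$, they do not meet $\partial G_0$. At least one of them meets $G_0$ and is therefore contained in it. Hence $\sigma_i$ is a.e.\ constant in $N^i\setminus G_0$. In $N^1\cap N^2$ the difference $\sigma_2-\sigma_1$ is thus zero on $G_0$ and a.e.\ constant elsewhere, so again it does not change sign.
\end{pf}

\section{The behavior of the indicator function near the interface}\label{asy}

In this section, we show that the lower bound in Theorem \ref{th:sampling} has the exact order. Following the approach of \cite{NW}, we approximate a singular solution whose singularity is close to $\partial D$. The radial fundamental solution has infinite energy at infinity when $p\geq n$, so we use a dipole instead.

\begin{lemma}\label{lem:dipole}
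There is $\Psi\in W^{1,p}_{\rm loc}(\R^n)$ with $\nabla\Psi\in L^p(\R^n)$ which is $p$-harmonic for $|x|>1$ and whose gradient does not vanish identically on any sphere $\{|x|=l\}$ with $l>1$.
\end{lemma}
\begin{pf}
Minimize $\int_{\R^n}|\nabla\Psi|^p\,dx$ among the functions in $W^{1,p}_{\rm loc}(\R^n)$ equal to $x_1$ in the unit ball. The direct method and strict convexity give a unique minimizer, which is $p$-harmonic for $|x|>1$. By uniqueness it is odd in $x_1$. Then $\operatorname{sgn}(x_1)|\Psi|$ is also a minimizer, so $\Psi\geq0$ for $x_1>0$. In the connected set $\{x_1>0,\ |x|>1\}$ the function $\Psi$ is not identically zero, in view of its trace on the unit sphere. It is therefore positive there. Thus $\Psi$ takes both signs on every sphere $\{|x|=l\}$.
\end{pf}

\begin{theorem}\label{th:distance}
Assume \eqref{eq:incl}, and let $D$ have a Lipschitz boundary. Then there are $c,C>0$ such that
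\[
c\,d(y)^n\leq I(y)\leq C\,d(y)^n\quad\textrm{ for all }y\in\Omega .
\]
\end{theorem}
\begin{pf}
By Theorem \ref{th:sampling}, only the upper bound for $y\in\overline D$ remains to be shown. Let $d(y)<\rho\leq\operatorname{diam}D$. Since $\partial D$ is Lipschitz, there is a point $a$ with
\[
|a-y|\leq2\rho,\qquad B(a,c_1\rho)\cap\overline D=\emptyset,
\]
where $c_1\in(0,1)$ depends only on $D$. By Lemma \ref{lem:dipole}, we can fix $x_*$, independently of $y$ and $\rho$, with $|x_*|=4/c_1$ and $\nabla\Psi(x_*)\neq0$. Put $s=|y-a|/|x_*|\leq c_1\rho/2$, and choose an orthogonal matrix $S$ with $S(y-a)=sx_*$. The function $v(x):=s\Psi(S(x-a)/s)$ is $p$-harmonic near $\overline D$, and
\[
|\nabla v(y)|=|\nabla\Psi(x_*)|,\qquad\int_D|\nabla v|^p\,dx\leq s^n\|\nabla\Psi\|_{L^p(\R^n)}^p .
\]
Multiply $v$ by a function in $C_c^\infty(\Omega)$ which equals one near $\overline D$. The product is $p$-harmonic outside a compact subset of the corridor \eqref{eq:G}. Theorem \ref{th:dense} gives $u_k\in\mathcal F_\Gamma$, $p$-harmonic in $\Omega$, which converge to $v$ in $W^{1,p}$ on a neighborhood of $\overline D$. By \eqref{eq:reg}, $\nabla u_k(y)\to\nabla v(y)$. Hence \eqref{eq:gap} yields
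\[
I(y)\leq C\lim_{k\to\infty}|\nabla u_k(y)|^{-p}\int_D|\nabla u_k|^p\,dx\leq C\rho^n .
\]
Finally let $\rho$ decrease to $d(y)$.
\end{pf}

\section{Concluding remarks}\label{con}

We proved Runge's theorem for the $p$-Laplace equation in all dimensions and used it to justify a sampling method for power-law conductors. From measurements on any open part of the boundary, the indicator function locates an inclusion point by point. For a Lipschitz inclusion it also gives the distance to the interface up to constant factors. The same approximation theorem shows that a piecewise constant conductivity is determined together with its interfaces. The proof uses $p\neq2$ in an essential way, since in a linear medium one field has no effect on another.

Two questions are left open. Our pipes require exact axial symmetry of the equation, which is why the conductivity must be piecewise constant along the corridor. We have not proved the approximation theorem, or uniqueness in the inverse problem, for general variable conductivities. Also, the argument gives no bound on the approximating voltages. Such a bound would be needed for a stability estimate and for treating noisy data.

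\end{document}
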